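# The Gaussian scaling law for random k-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge3$, we prove that the number of clauses at which a random $k$-SAT formula on $n$ variables becomes unsatisfiable is asymptotically normal, with variance $(\sigma_k^2+o(1))n$ and $\sigma_k>0$. This determines the shape of the satisfiability transition inside its critical window. To leading order, the fluctuation is a linear function of the counts of small trees in the formula. Consequently, satisfiability inside the window can be predicted from local statistics with arbitrarily small error probability.

## 1. Introduction

Fix $k\ge3$. Let $\mathcal C$ be the set of $2^k\binom nk$ clauses on $k$ distinct variables out of $n$. Draw clauses independently and uniformly from $\mathcal C$, and let $M_n$ be the least $m$ for which the first $m$ clauses are unsatisfiable. A random formula with $m$ clauses is thus satisfiable with probability $\mathbb P(M_n>m)$.

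### Previous results

Dembo and Montanari [DM] determined the finite-size scaling of the core of a random hypergraph. The window has width of order $\sqrt n$, the limiting profile is Gaussian, and the first correction is of order $n^{-1/6}$. They expected this behaviour to be universal across a wide range of combinatorial problems. Gaussian profiles are also known for erasure decoding [AMRU], $k$-cores [JL] and XORSAT [Go]. In each case a peeling algorithm governs the fluctuations.

No such description is available for $k$-SAT, where the finite-size scaling problem goes back to Kirkpatrick and Selman [KS]. The best known results are the following.

* **Location.** Friedgut [F] proved that the transition is sharp. Ding, Sly and Sun [DSS] proved for large $k$ that $M_n/n$ converges in probability to a constant $\alpha_k\in(0,\infty)$. Carenini [C] proved this for all $k\ge3$, and OpenAI [O] gave another proof (see [Ga]). Panchenko [P] identified $\alpha_k$ by a variational formula.
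* **Width.** Wilson [W] proved that lowering the probability of satisfiability from $2/3$ to $1/3$ takes $\Omega(\sqrt n)$ clauses. Carenini [C] proved the upper bound $O(n^{1/2+1/k})$. OpenAI [O] proved $\operatorname{Var}M_n=\Theta(n)$.

To my knowledge, neither a limiting profile nor the convergence of $\operatorname{Var}(M_n)/n$ was known for any fixed $k\ge3$.

### New results

**Theorem 1.** For every $k\ge3$ there is $\sigma_k\in(0,\infty)$ such that
$$\frac{\operatorname{Var}M_n}{n}\to\sigma_k^2,\qquad \frac{M_n-\mathbb EM_n}{\sqrt n}\Rightarrow\mathcal N(0,\sigma_k^2).$$
In particular, if $\Phi$ is the standard normal distribution function, then
$$\sup_m\left|\,\mathbb P(\text{a random formula with $m$ clauses is satisfiable})-\Phi\Big(\frac{\mathbb EM_n-m}{\sigma_k\sqrt n}\Big)\right|\to0 .$$

The second theorem identifies the source of the fluctuation. A set $G\subset\mathcal C$ is a *tree* if its variable–clause incidence graph is a tree. Two sets are *isomorphic* if they differ by renaming and negating variables. Write $|G|$, $v(G)$ and $\operatorname{aut}(G)$ for the numbers of clauses, variables and automorphisms, and put
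$$\mu_G=2^{v(G)}(k!/2^k)^{|G|}/\operatorname{aut}(G).$$
For $0<\alpha<\alpha_k$, let $\xi$ be the set of the first $\operatorname{Poisson}(\alpha n)$ clauses. It contains each clause independently with probability $p=1-e^{-\alpha n/|\mathcal C|}$. Define the centred counts
$$\chi_G=\prod_{c\in G}(\mathbf 1_{c\in\xi}-p),\qquad X_G=\sum_{G'\cong G}\chi_{G'} .$$

**Theorem 2.** There are real numbers $\lambda_T$, indexed by isomorphism types of trees, and a constant $K=K(k)$, such that for all $0<\alpha<\alpha_k$ and $J\ge2$,
$$\limsup_{n\to\infty}\frac1n\,\mathbb E\Big(M_n-\mathbb EM_n-\sum_{2\le|T|\le J}\lambda_TX_T\Big)^2\le K\Big(\alpha_k-\alpha+\frac1J\Big).$$
Moreover, $\sigma_k^2=\sum_{|T|\ge2}\lambda_T^2\,\mu_T\,\alpha_k^{|T|}$.

**Corollary 3.** For every $\eta>0$ there is a randomized polynomial-time algorithm which, given $\lfloor\mathbb EM_n\rfloor$ as advice, predicts whether a random formula with $m$ clauses is satisfiable with error probability at most $\eta$. This holds for all large $n$, uniformly in $m$.

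This includes the values of $m$ at which half of all formulas are satisfiable. There, prediction with about 70% accuracy had been observed experimentally for $k=3$ [XHL].

Theorem 1 is centred at $\mathbb EM_n=\alpha_kn+o(n)$. I do not prove that $\mathbb EM_n-\alpha_kn=o(\sqrt n)$, and I obtain no rate of convergence.

### Idea of the proof

An influence bound shows that $M_n$ is close to a polynomial in the asymptotically Gaussian tree counts. The difficulty is to prove that this polynomial is linear. Two competing mechanisms could, for example, produce the maximum or the minimum of two Gaussians. We exclude this by showing that each small constraint has a deterministic price, measured in ordinary clauses.

The main new tool is the *switch*. This is a finite tree expressing "satisfy either $a$ copies of a given constraint or $b$ ordinary clauses". Switches occur with positive density in the random formula itself, and the last satisfying assignment takes the cheaper option.

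If the price fluctuated, that assignment would sometimes prefer the $a$ constraints to $b$ clauses, and sometimes prefer $b'>b$ clauses to the $a$ constraints. Interpolation lets us combine the two choices. We could then add linearly many clauses almost for free, which is impossible.

Sections 2 and 3 adapt known arguments, with full proofs because we need uniform versions. Sections 4 and 5 contain the switch argument. Sections 6 and 7 deduce the theorems.

Throughout, $K$ denotes a constant depending only on $k$. A constant $C$ may also depend on other fixed data, but not on the number of variables, which is always assumed large. We write $(x)_j$ for the falling factorial, and "whp" for "with probability tending to one".

## 2. The cost of a constraint

Let $W$ be a set of $N$ *exposed* variables. Uniform $k$-clauses on $W$ arrive at the times of a rate-one Poisson process. Let $V_t(\psi)$ be the number of arrivals by time $t$ that are violated by $\psi\in\{0,1\}^W$. For $S\subset\{0,1\}^W$ and an integer $0\le r\le N$, put
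$$H_r(S)=\inf\{t\ge0:V_t(\psi)>r\text{ for all }\psi\in S\},\qquad H(S)=H_0(S).$$
We write simply $H$ when $S$ is the whole cube. A *last survivor* of $S$ is an element with $V_t(\psi)=0$ for all $t<H(S)$.

Since $V_t(\psi)$ is Poisson with mean $2^{-k}t$, a union bound gives
$$\mathbb P(H_r(S)>t)\le 4^Ne^{-t/2^{k+1}}.\tag{1}$$
Put $L=2^{k+2}$. Then $\|H_r(S)\|_2\le KN$, and every moment of $(H_r(S)-LN)_+$ is exponentially small.

A *seed* is a finite list $G$ of clauses with lengths between $k$ and $2k$. It may also use *hidden* variables, which lie outside $W$ and never occur in arrivals. Let $[G]$ be the set of assignments of $W$ that extend to satisfy $G$. Write $S\wedge G=S\cap[G]$ and $H_r(G)=H_r([G])$. We use the same notation for shorter clauses.

Graph terms refer to the incidence graph. A seed is *sparse* if each component is a tree or is unicyclic.

The following lemma is a uniform version of the estimate behind OpenAI's variance bounds [O]. Its proof follows their method, which compares short and long clauses as in [C].

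**Lemma 2.1.** Suppose membership in $S$ does not depend on the variables of a clause $c$, and let $D=H_r(S)-H_r(S\wedge c)$. Then $\|D\|_{4/3}\le K$ if $c$ has at least two literals, and $\|D\|_2\le K$ if it has at least three.

*Proof.* We may take $c=x_1\vee\dots\vee x_d$ with $d\in\{2,3\}$. Put $\rho=2d/3$, $W'=W\setminus\{x_1,\dots,x_d\}$ and $N'=|W'|$. By (1), we may truncate both hitting times at $LN$.

Call a function $g:\{0,1\}^{W'}\to\{0,1,\dots,\infty\}$ *dead* if $\min g>r$, and *alive* otherwise. Adding a clause to $g$ means adding the indicator that the clause is violated.

Let $g_t(\psi)$ be the value of $V_t$ at the extension of $\psi$ by $x_1=\dots=x_d=0$, or $\infty$ if that extension is not in $S$. The process $g$ depends only on arrivals containing no literal $\bar x_i$. Let $\zeta$ be the minimum of its death time and $LN$.

Let $h_i(\psi)$ count the arrivals by time $LN$ that contain $\bar x_i$, contain no other $\bar x_j$, and have all their $W'$-literals false under $\psi$. The $h_i$ are i.i.d. and independent of $g$. At the extension in which only $x_i$ is true, $V_t\le g_t+h_i$ for $t\le LN$.

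Hence, at any time $t<LN$ with $H_r(S\wedge c)\le t<H_r(S)$, the function $g_t$ is alive and every $g_t+h_i$ is dead. Define
$$Y_t=\mathbb P(g_t+h_1\text{ is dead}\mid g),\qquad I=\int_0^\zeta Y_t^{3/2}\,dt .$$
Then $Y_t$ is a function of $g_t$ and is nondecreasing in $t$. We have $D\le\zeta$, and for $u<\zeta$,
$$\mathbb P(D>u\mid g)\le Y_{\zeta-u}^d,\qquad uY_{\zeta-u}^{3/2}\le I.$$
Therefore
$$\mathbb E[D^\rho\mid g]\le\rho\int_0^\zeta\big(uY_{\zeta-u}^{3/2}\big)^{\rho-1}Y_{\zeta-u}^{3/2}\,du\le\rho I^\rho .$$
It remains to show that $\mathbb EI^2\le K$.

If $\min g=r$, let $\phi(g)$ be the number of variables that are constant on the minimizers of $g$. Otherwise put $\phi(g)=0$. The probability that $g$ is alive and is killed by one uniform $s$-clause on $W'$ is $\pi_s(g)=2^{-s}(\phi)_s/(N')_s$. Since $\frac32(k-1)\ge k$,
$$\pi_{k-1}^{3/2}\le(\phi/N')^k\le K(\pi_k+N^{-k}).\tag{2}$$

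Let $g^{(j)}$ be $g$ with $j$ independent uniform $(k-1)$-clauses added, and let $q_j(g)$ be the probability that $g^{(j)}$ is dead. Put
$$\delta_j(g)=q_{j+1}(g)-q_j(g)=\mathbb E\pi_{k-1}(g^{(j)}).$$
Adding a uniform $k$-clause on $W'$ increases $q_j(g)$ by $\mathbb E\pi_k(g^{(j)})$ on average. Such clauses arrive at rate at least $1/2$, and $q_j(g_t)$ is nondecreasing and at most $1$. So (2) and Jensen's inequality give, uniformly in $j$ and $s\le LN$,
$$\mathbb E\Big[\int_s^{LN}\delta_j(g_t)^{3/2}dt\ \Big|\ (g_u)_{u\le s}\Big]\le K.$$

Outside an event of probability $K/N$, the function $h_1$ is a sum of a Poisson number of uniform $(k-1)$-clauses, with mean at most $kL$. Let $w_j$ be the probability that this number exceeds $j$. Then $\sum_jw_j\le kL$, and for $t<\zeta$,
$$Y_t\le\sum_{j\ge0}w_j\delta_j(g_t)+K/N.$$
Jensen's inequality now gives $\mathbb E[\int_s^\zeta Y_t^{3/2}dt\mid(g_u)_{u\le s}]\le K$ on $\{s<\zeta\}$. Applying this bound twice,
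$$\mathbb EI^2=2\,\mathbb E\int_0^\zeta Y_s^{3/2}\int_s^\zeta Y_t^{3/2}\,dt\,ds\le K.\qquad\square$$

**Corollary 2.2.** Let $G$ be sparse, let $G'\subset G$, and suppose $S$ does not depend on the variables of $G$. Then
$$\|H_r(S\wedge G')-H_r(S\wedge G)\|_{4/3}\le K|G|.$$

*Proof.* By monotonicity we may take $G'$ empty. Any $j$ clauses of $G$ span at least $(k-1)j\ge2j$ variables. By Hall's theorem we can keep two literals in each clause so that no variable is kept twice. The resulting 2-clauses imply $G$. Those containing a hidden variable impose no constraint on $W$. Apply Lemma 2.1 to the others, one at a time. $\square$

If $S\ne\emptyset$ and $c$ is a uniform $k$-clause on $W$, conditioning on the first arrival gives
$$\mathbb E[H(S)-H(S\wedge c)]=1.\tag{3}$$

**Lemma 2.3.** There is $\kappa=\kappa(k)\in(0,1/(4k)]$ with the following property. Let $G$ be a forest whose components $T$ satisfy $\sum|T|^2\le\kappa N$. Let $d$ be a $k$-clause on exposed variables not occurring in $G$. Then $\mathbb E[H(G)-H(G\wedge d)]\ge\frac12$.

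*Proof.* Use (3) with $S=[G]$. The probability that $c$ meets some component twice is at most $K\kappa/N$. By (1), this case contributes at most $K\kappa$.

If $c$ meets $G$ but meets no component twice, it forms a tree with the components it meets. Their total number of clauses has mean at most $K\kappa$. By Corollary 2.2, this case also contributes at most $K\kappa$.

Every other $c$ has the same expected cost as $d$, by symmetry. So that cost is at least $1-K\kappa$. $\square$

## 3. Thresholds with a seed

Isomorphisms of seeds must respect the distinction between hidden and exposed variables. A *profile* is a nonnegative vector $\nu=(\nu_T)$, indexed by isomorphism types of tree seeds, such that $\sum_T|T|^2\nu_T\le\kappa$.

A sequence of sparse seeds $G_N$, with $N\to\infty$ possibly along a subsequence, *has profile* $\nu$ if:

* for each $T$, it has $(\nu_T+o(1))N$ components isomorphic to $T$;
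* $|G_N|/N\to\sum_T|T|\nu_T$.

An example is the *standard seed*, which has $\lfloor\nu_TN\rfloor$ copies of each $T$. We identify a forest with its vector of component counts, so expressions such as $\nu+\gamma(A-A')$ make sense.

**Proposition 3.1.** For each profile $\nu$ there is a number $f(\nu)$ such that $H(G_N)/N\to f(\nu)$ in $L^1$ for every sequence with profile $\nu$. Moreover,
$$f\big(\tfrac12(\nu+\nu')\big)\ge\min\{f(\nu),f(\nu')\}.\tag{4}$$
Finally, $f(0)=\alpha_k$, and $\mathbb P(H>\alpha N)$ is exponentially small for each $\alpha>\alpha_k$.

The proof combines the interpolation method [FL, BGT] with a deletion argument of OpenAI, presented in [P].

*Proof.* First fix $J$, and consider only forests whose components have at most $J$ clauses.

*Interpolation.* Let $\mathcal E(G)=\min_{\psi\in[G]}V_{\alpha N}(\psi)$. Suppose $G=G_1\sqcup G_2$ and $W=W_1\sqcup W_2$, with $|W_i|=N_i$. For $s\in[0,1]$, add a Poisson number of clauses on $W$ with mean $s\alpha N$, and on each $W_i$ with mean $(1-s)\alpha N_i$.

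Let $\phi_i$ count the variables of $W_i$ that are constant on the assignments in $[G]$ with fewest violations. The derivative in $s$ of the expected minimum is
$$\alpha2^{-k}\,\mathbb E\Big[N\frac{(\phi_1+\phi_2)_k}{(N)_k}-\sum_{i=1}^2N_i\frac{(\phi_i)_k}{(N_i)_k}\Big].$$
Since $N(\phi)_k/(N)_k=N(\phi/N)^k+O(1)$, convexity bounds this by $K\alpha$. Thus
$$\mathbb E\mathcal E(G_1\sqcup G_2)\le\mathbb E\mathcal E(G_1)+\mathbb E\mathcal E(G_2)+K\alpha.\tag{5}$$

Adding or deleting a component changes $\mathcal E$ by at most the number of arrivals that meet it, which has bounded mean. Fekete's lemma, applied to standard seeds, therefore gives a limit $e(\nu,\alpha)=\lim\mathbb E\mathcal E(G_N)/N$. The limit is the same for every sequence with profile $\nu$, and (5) makes it midpoint convex in $\nu$.

Define $f(\nu)=\sup\{\alpha\ge0:e(\nu,\alpha)=0\}$. Then (4) holds.

One arrival changes $\mathcal E$ by at most one. So for each $\eta>0$, the probability that $|\mathcal E-\mathbb E\mathcal E|>\eta N$ is exponentially small. Together with (1), this gives $f(\nu)\le L$. It also shows that $\mathbb P(H(G_N)>\alpha N)$ is exponentially small for $\alpha>f(\nu)$. Hence $(H(G_N)/N-f(\nu))_+\to0$ in $L^1$.

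*Deletion.* Abbreviate $H_r=H_r(G_N)$, and let $H_r^{-x}$ be its value after the arrival $x$ is removed. Just before time $H_{r+1}$, an optimal assignment violates exactly $r+1$ arrivals. Each of them satisfies $H_r^{-x}\ge H_{r+1}$. Therefore
$$(r+1)(H_{r+1}-H_r)^{4/3}\le\sum_x(H_r^{-x}-H_r)^{4/3}.\tag{6}$$

By the Mecke formula [LP], the mean of the right side is the integral over $t$ of the $4/3$-moment of the loss caused by inserting a uniform clause $c$ at time $t$. This loss is at most
$$\min\{H_r(G_N)-H_r(G_N\wedge c),\ (H_r-t)_+\}.$$
The seed $G_N\wedge c$ is sparse except with probability $O(N^{-2})$, and its components have bounded size. By Corollary 2.2 and (1), the integral is at most $CN$.

It follows that $\mathbb E[H_{r+1}-H_r]\le C(N/(r+1))^{3/4}$, and so $\mathbb E[H_r-H_0]\le CN^{3/4}r^{1/4}$. If $\alpha<f(\nu)$ and $r=\lfloor\eta N\rfloor$, then $H_r>\alpha N$ whp. Hence $\liminf\mathbb EH(G_N)/N\ge\alpha-C\eta^{1/4}$. Letting $\eta\downarrow0$ and $\alpha\uparrow f(\nu)$ proves the $L^1$ convergence.

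*General profiles.* Keep only the tree components with at most $J$ clauses. By Corollary 2.2, this changes $H(G_N)/N$ in $L^1$ by at most $K\sum_{|T|>J}|T|\nu_T+o(1)$. Letting $J\to\infty$ gives both the convergence and (4).

Finally, $H/N$ and $M_N/N$ have the same limit, so $f(0)=\alpha_k$. $\square$

## 4. Switches

### Padding

Let $T$ be a tree of $k$-clauses with all variables exposed. Choose a clause $c\in T$ that shares at most one variable with the other clauses. Then $T^-=T\setminus\{c\}$ is a tree or is empty. Order the literals of $c$ so that the last variable does not occur in $T^-$, and let $\tilde c$ be $c$ without its last literal.

Fix an integer $R\ge1$. Take $1+(k-3)R$ disjoint copies of $T$, with distinguished clauses $c$ and $c_{ij}$ for $i\le k-3$, $j\le R$. Deleting the distinguished clauses leaves a forest $B$ of copies of $T^-$. With new hidden variables $w_1,\dots,w_{k-3}$, define the *arm* $A$ and the *padded clause* $c^*$ by
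$$A=B\wedge\bigwedge_{i,j}(\bar w_i\vee\tilde c_{ij}),\qquad c^*=c\vee w_1\vee\dots\vee w_{k-3}.$$
Then $[A]=[B]$, and $A\wedge c^*$ is a tree. The only purpose of padding is to reach length $2k-3$. For $k=3$ we simply have $A=T^-$ and $c^*=c$.

**Lemma 4.1.** If $S$ does not depend on the variables of $A\wedge c^*$, then
$$0\le\mathbb E[H(S\wedge A\wedge c^*)-H(S\wedge B\wedge c)]\le K|T|R^{-1/4}.$$

*Proof.* The difference lies between $0$ and $H(S\wedge B)-H(S\wedge B\wedge c)$. By Corollary 2.2, its $L^{4/3}$ norm is at most $K|T|$.

If the difference is positive, a last survivor of $S\wedge A\wedge c^*$ violates $c$. For some $i$ it therefore satisfies every $\tilde c_{ij}$. Hence
$$H(S\wedge B\wedge\tilde c)<H(S\wedge B\wedge\tilde c_{ij})\quad\text{for all }j\le R.$$
For fixed $i$ these $R+1$ times are exchangeable. So the difference is positive with probability at most $k/(R+1)$. Apply Hölder's inequality. $\square$

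### The switch

Fix $T$ with $|T|\ge2$, and an integer $a\ge1$. Take $a$ arms for $(T,c)$, with padded clauses $c_1^*,\dots,c_a^*$. Take also $b$ arms for the one-clause tree, with padded clauses $d_1^*,\dots,d_b^*$. All of these use disjoint variables.

The *switch* $\Gamma_b$ consists of these arms, a new hidden variable $z$, and the *links*
$$z\vee c_i^*\quad(i\le a),\qquad\bar z\vee d_j^*\quad(j\le b).$$
It is a tree. Let $\Gamma_b^0$ and $\Gamma_b^1$ be the forests obtained by setting $z=0$ and $z=1$. Their unpadded versions are
$$P=\bigwedge_{i\le a}(B_i\wedge c_i),\qquad Q_b=\bigwedge_{i\le a}B_i\ \wedge\ \bigwedge_{j\le b}d_j .$$
These are forests of $k$-clauses with no hidden variables, and
$$[P]\subset[\Gamma_b^0]\subset[\Gamma_b],\qquad[Q_b]\subset[\Gamma_b^1]\subset[\Gamma_b].\tag{7}$$

If $S$ does not depend on the variables of $\Gamma_b$, applying Lemma 4.1 to one arm at a time gives
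$$\begin{aligned}\mathbb E[H(S\wedge\Gamma_b^0)-H(S\wedge P)]&\le K|T|aR^{-1/4},\\ \mathbb E[H(S\wedge\Gamma_b^1)-H(S\wedge Q_b)]&\le KbR^{-1/4}.\end{aligned}\tag{8}$$

The next lemma says that choosing which switches to set after seeing the arrivals gains only $o(a+b)$ per switch.

**Lemma 4.2.** Let $G_N$ have profile $\nu$, with $m=\lfloor\theta N\rfloor$ designated components that are copies of $\Gamma=\Gamma_b$, where $\theta>0$. Let $s_N/N\to\beta$, $\iota\in\{0,1\}$ and $\delta\in(0,1)$.

Suppose that, with probability at least $\delta$, some assignment satisfies $G_N$ and all arrivals by time $s_N$, and has $z=\iota$ in at least $\delta m$ designated switches. Then
$$f\big(\nu+\delta\theta(\Gamma^\iota-\Gamma)\big)\ge\beta-C_0\,\theta\,(a+b)^{7/8}/\delta,$$
where $C_0$ depends only on $k$, $T$ and $R$.

Replacing a tree by a forest with no more clauses cannot increase $\sum|T|^2\nu_T$. So the argument of $f$ is a profile, as are the similar expressions in Section 5.

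*Proof.* Here "link" means a link of a designated switch. There are $q=m(a+b)$ of them. Let $z_1,\dots,z_m$ be the switch variables.

For $I\subset\{1,\dots,m\}$ with $|I|=\lfloor\delta m\rfloor$, consider the assignments that have $z_i=\iota$ for all $i\in I$, and satisfy all non-link clauses of $G_N$ and all arrivals by time $s_N$. Let $D_I$ be the least number of links violated by such an assignment. By hypothesis, $\mathbb P(\min_ID_I=0)\ge\delta$.

*All the $D_I$ are close.* Permute the $ma$ arms of the first kind, with their padded clauses, uniformly among their $ma$ positions. Independently permute the $mb$ arms of the second kind. The rewired seed is isomorphic to $G_N$ by an isomorphism that fixes every $z_i$. So the joint law of the $D_I$ is unchanged.

Condition on the arrivals. The $z_i$ occur only in links, so finiteness of $D_I$ depends on neither $I$ nor the wiring. Suppose it is finite. All the $D_I$ have the same conditional law, and a transposition of two arms changes each by at most $2$. Azuma's inequality, applied while exposing the permutations, gives
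$$\mathbb P\big(|D_I-\mathbb E[D_I\mid\text{arrivals}]|\ge3\sqrt{qm}\ \big|\ \text{arrivals}\big)\le2e^{-m}.$$
There are at most $2^m$ sets $I$. Hence, for any fixed $I_0$ and $r=\lfloor6\sqrt{qm}\rfloor$,
$$\mathbb P(D_{I_0}\le r)\ge\delta-o(1).\tag{9}$$

*Restoring the violated links is cheap.* Let $S_j$ be the set of assignments of $W$ that have an extension with $z_i=\iota$ for $i\in I_0$, violating at most $j$ links and no other clause of $G_N$. Define $S_j^\ell$ in the same way with the link $\ell$ deleted.

If $H(S_{j+1})>H(S_j)$, a last survivor of $S_{j+1}$ has an extension that violates exactly $j+1$ links. It lies in $S_j^\ell$ for each of those links. Thus
$$(j+1)\big(H(S_{j+1})-H(S_j)\big)^{4/3}\le\sum_\ell\big(H(S_j^\ell)-H(S_j)\big)^{4/3}.$$

Let $A$ and $c^*$ be the arm and padded clause of $\ell$. Define $S'$ like $S_j$, but with both $\ell$ and $A$ deleted. Then $S'$ does not depend on the variables of $A\wedge c^*$, and
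$$S'\wedge A\wedge c^*\subset S_j\subset S_j^\ell\subset S'.$$
By Corollary 2.2, each term in the sum has mean at most a constant $C=C(k,T,R)$. Therefore
$$\mathbb E[H(S_r)-H(S_0)]\le C\sum_{j=1}^r(q/j)^{3/4}\le Cq^{3/4}r^{1/4}\le C_0\,m\,(a+b)^{7/8}.$$

By Proposition 3.1, $H(S_0)/N\to f':=f(\nu+\delta\theta(\Gamma^\iota-\Gamma))$. By (9), $H(S_r)>s_N$ with probability at least $\delta-o(1)$. Hence $\delta(\beta-f')\le C_0\theta(a+b)^{7/8}$. $\square$

## 5. Every tree has a deterministic price

Keep the notation of Section 4. With the number of exposed variables tending to infinity, define
$$u_+(b)=\limsup\mathbb E\big(H(P)-H(Q_b)\big)_+,\qquad u_-(b)=\limsup\mathbb E\big(H(Q_b)-H(P)\big)_+ .$$
Corollary 2.2 gives a constant $K_1=K_1(k)\ge1$ such that
$$\|H(Q_0)-H(P)\|_{4/3}\le K_1|T|a,\qquad\|H(Q_b)-H(Q_{b+1})\|_{4/3}\le K_1.\tag{10}$$

**Lemma 5.1.** Given $T$, $\eta\in(0,1)$ and $\Lambda\ge1$, there are $R$ and $a\ge1/\eta$ such that
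$$\min\{u_+(b),u_-(b')\}\le\eta a\qquad\text{whenever }b\ge1\text{ and }b+\eta a\le b'\le\Lambda a.$$

*Proof.* **Step 1: constants.** Choose $R$ so that both bounds in (8) are at most $\eta a/20$ for all $a$ and all $b\le\Lambda a$. Define $\delta$ by $K_1(|T|+\Lambda)(8\delta)^{1/4}=\eta/2$. Then choose $a\ge1/\eta$ so large that
$$C_0\,(a+\Lambda a)^{7/8}/\delta^2\le\eta a/20.\tag{11}$$
Suppose, for a contradiction, that $u_+(b)>\eta a$ and $u_-(b')>\eta a$.

If $H(\Gamma_b^0)\le H(\Gamma_b^1)$, then (7) gives $H(P)-H(Q_b)\le H(\Gamma_b^1)-H(Q_b)$. So (8), (10) and Hölder's inequality yield
$$\mathbb E\big(H(P)-H(Q_b)\big)_+\le\frac{\eta a}{20}+K_1(|T|+\Lambda)\,a\;\mathbb P\big(H(\Gamma_b^0)>H(\Gamma_b^1)\big)^{1/4}.$$
The same argument applies to $b'$ with the two options exchanged. Thus, for each of the two pairs $(\Gamma,\iota)=(\Gamma_b,0)$ and $(\Gamma_{b'},1)$,
$$\mathbb P\big(H(\Gamma^\iota)>H(\Gamma^{1-\iota})\big)\ge8\delta\tag{12}$$
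for infinitely many system sizes. The sizes may differ between the two pairs.

**Step 2: a seed inside the unseeded process.** Every link has $2k-2$ literals. Split it into halves $\ell_1,\ell_2$, and replace it by $(\ell_1\vee y)\wedge(\ell_2\vee\bar y)$ with a new hidden variable $y$. This turns $\Gamma$ into an equivalent tree $\Gamma^\circ$ of $k$-clauses. Let $h=h(\Gamma)$ be its number of hidden variables.

Consider the unseeded process on $n$ variables. A fixed forest has profile $0$. By Proposition 3.1 we can therefore choose $\tau_n\to\infty$, with $\tau_n=o(n)$, so that the following times are whp within $\tau_n/2$ of $\alpha_kn$:

* the time $H$ on $n$ variables;
* the times $H(\Gamma^0)$ and $H(\Gamma^1)$ on $n-h$ exposed variables, for both switches.

Put $t_\pm=\alpha_kn\pm\tau_n$.

Let $\varepsilon\in(0,\alpha_k)$ be sufficiently small in terms of all the data chosen so far. Fix a set $U$ of $\lfloor\varepsilon n\rfloor$ variables, let $W$ be its complement, and put $N=|W|$. Let $G_n$ consist of all clauses that arrive by time $\varepsilon n$, together with all clauses that meet $U$ and arrive by time $t_-$. Regard $G_n$ as a seed in which the variables of $U$ are hidden.

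The remaining arrivals up to time $t_-$ are independent of $G_n$. After a time change, they form a rate-one process on $W$ run for time
$$s_n=(t_--\varepsilon n)\frac{(N)_k}{(n)_k}=(\beta+o(1))N,\qquad\beta=(1-\varepsilon)^{k-1}(\alpha_k-\varepsilon).$$

We check that $G_n$ is subcritical. The expected number of its clauses containing two given variables $x,y$ is at most $K(\varepsilon+\mathbf 1_U(x)+\mathbf 1_U(y))/n$. This matrix has Frobenius norm at most $K\sqrt\varepsilon$. So the expected number of incidence paths with $j$ clauses is at most $n(K\sqrt\varepsilon)^j$.

A component with two independent cycles contains a path together with two further incidences between its nodes. The expected number of such configurations is $O(n^{-1}\sum_jj^4(K\sqrt\varepsilon)^j)=o(1)$. Hence $G_n$ is whp sparse. The path bound also gives
$$\mathbb E\sum_{\text{components }A\text{ of }G_n}|A|\,v(A)\le K\sqrt\varepsilon\,n.\tag{13}$$

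By first and second moments, each tree seed $T'$ of $k$-clauses occurs $(\nu_{T'}+o(1))N$ times as a component, in probability, for some $\nu_{T'}>0$. Unicyclic components of any fixed size have bounded expected number. Together with (13), this shows that $\nu$ is a profile for small $\varepsilon$, and that $G_n$ has profile $\nu$ in probability.

Replace all components $\Gamma_b^\circ$ and $\Gamma_{b'}^\circ$ by the equivalent $\Gamma_b$ and $\Gamma_{b'}$. Call the resulting profile $\nu$ again, and fix $0<\theta<\min\{\nu_{\Gamma_b},\nu_{\Gamma_{b'}}\}$.

Using $t_+$ in place of $t_-$ gives the same $\nu$ and the same $\beta$. The formula at time $t_+$ is whp unsatisfiable. Therefore
$$f(\nu)\le\beta.\tag{14}$$

**Step 3: the last survivor takes the cheaper option.** Fix one of the two pairs $(\Gamma,\iota)$. Restrict to those $n$ for which (12) holds on $n-h$ exposed variables. Let $\psi^*$ be a last survivor of the unseeded process on $n$ variables.

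Fix a labelled copy of $\Gamma^\circ$, with hidden variables in $U$ and exposed variables in $W$. Condition on its being a component of $G_n$. Its clauses then arrive by time $t_-$, no other clause of $G_n$ meets it, and the rest of the Poisson process is unaffected.

Compare this with a second process. It consists of the same copy, with the same arrival times, and an unconditioned process of all clauses that avoid the $h$ hidden variables of the copy. The two processes can be coupled to agree up to time $t_+$, except on two events:

* The second process has an additional arrival that qualifies for $G_n$ and meets an exposed variable of the copy. This has probability at most $K\varepsilon|\Gamma^\circ|$.
* The first process has an arrival in $(t_-,t_+]$ that meets a hidden variable of the copy. This has probability $o(1)$.

In the second process, the sets of assignments with $z=0$ and with $z=1$ whp die in $(t_-,t_+)$. Their death times are then $H(\Gamma^0)$ and $H(\Gamma^1)$ on $n-h$ exposed variables, up to a common factor $1+O(1/n)$. By (12), since $\varepsilon$ is small,
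$$\mathbb P\big(H>t_-,\ \psi^*(z)=\iota\ \big|\ \text{the copy is a component of }G_n\big)\ge4\delta.$$

Now designate $m=\lfloor\theta N\rfloor$ components of this type uniformly at random, each with a uniformly random labelling. There are whp enough of them. Sum the last bound over labelled copies, and use the concentration of the number of such components. This shows that the fraction of designated switches with $\psi^*(z)=\iota$, multiplied by $\mathbf 1_{H>t_-}$, has mean at least $4\delta-o(1)$. It is therefore at least $\delta$ with probability at least $3\delta-o(1)$.

On $\{H>t_-\}$, the assignment $\psi^*$ satisfies $G_n$ and the independent process on $W$ up to time $s_n$. We can therefore fix deterministic outcomes of $G_n$ and of the designation that have profile $\nu$ and satisfy the hypothesis of Lemma 4.2.

Put $\gamma=\delta\theta$. Lemma 4.2 and (11) give
$$f\big(\nu+\gamma(\Gamma^\iota-\Gamma)\big)\ge\beta-\gamma\eta a/20.$$
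By (8), removing the padding from one copy of $\Gamma^\iota$ at a time costs at most a further $\gamma\eta a/20$. Doing this for both pairs, we obtain
$$f\big(\nu+\gamma(P-\Gamma_b)\big)\ge\beta-\frac{\gamma\eta a}{10},\qquad f\big(\nu+\gamma(Q_{b'}-\Gamma_{b'})\big)\ge\beta-\frac{\gamma\eta a}{10}.\tag{15}$$

**Step 4: the contradiction.** Let
$$\nu_1=\nu+\tfrac\gamma2(P+Q_{b'}-\Gamma_b-\Gamma_{b'}),\qquad\nu_2=\nu+\tfrac\gamma2(P+Q_b-\Gamma_b-\Gamma_{b'}).$$
By (4) and (15), $f(\nu_1)\ge\beta-\gamma\eta a/10$.

On the other hand, $\nu_2$ arises from $\nu$ by replacing copies of $\Gamma_{b'}$ with $P$, and copies of $\Gamma_b$ with $Q_b$. By (7), both replacements strengthen the seed. So $f(\nu_2)\le f(\nu)\le\beta$, by (14).

Finally, $\nu_1$ is $\nu_2$ with isolated clauses added at density $\gamma(b'-b)/2\ge\gamma\eta a/2$. Lemma 2.3, applied to standard seeds, gives
$$f(\nu_1)\le f(\nu_2)-\gamma\eta a/4\le\beta-\gamma\eta a/4.$$
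This is a contradiction. $\square$

**Proposition 5.2.** For each tree $T$ with $|T|\ge2$ there is a constant $C_T$ such that, for every $\eta\in(0,1)$, some choice of $R$, $a$ and $b$ gives
$$\limsup_{n\to\infty}\|H(P)-H(Q_b)\|_{8/7}\le C_T\sqrt\eta\;a .$$

*Proof.* Take $R$ and $a$ from Lemma 5.1 with $\Lambda=2K_1|T|+5$. We have $u_+(0)=0$. Lemma 2.3 and (10) give $u_+(b)\ge b/2-K_1|T|a$.

Let $b$ be the largest integer with $u_+(b)\le\eta a$. Then $b\le2(K_1|T|+1)a$. Put $b'=b+1+\lceil\eta a\rceil$, so that $b'\le b+3\eta a\le\Lambda a$.

Since $u_+(b+1)>\eta a$, Lemma 5.1 gives $u_-(b')\le\eta a$. By (10), $u_-(b)\le(1+3K_1)\eta a$. Hence
$$\limsup\|H(P)-H(Q_b)\|_1\le(2+3K_1)\eta a.$$
By (10) again, the $L^{4/3}$ norm is at most $K_1(|T|+\Lambda)a$. Conclude with $\|\cdot\|_{8/7}\le\|\cdot\|_1^{1/2}\|\cdot\|_{4/3}^{1/2}$. $\square$

## 6. The orthogonal expansion

From now on there are $n$ exposed variables and no hidden ones. We use an orthogonal expansion in subformula counts, as in Janson's method for random graphs [J].

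Fix $0<\alpha<\alpha_k$ and put $t=\alpha n$. Let $\mathcal F_t$ be the history up to time $t$, and let $\xi$ be the set of clauses that have arrived by then. For deterministic $A\subset\mathcal C$, put $F(A)=\mathbb EH(A)$. Write $F$ for the random variable $F(\xi)$. The Markov property gives $F(\xi\cup A)=\mathbb E[(H(A)-t)_+\mid\mathcal F_t]$. Hence, for $\rho\ge1$,
$$\|F(\xi\cup A)-F(\xi\cup A')\|_\rho\le\|H(A)-H(A')\|_\rho.\tag{16}$$

Expand $F=\sum_{G\subset\mathcal C}\hat F(G)\chi_G$. By symmetry, $\hat F(G)$ depends only on the isomorphism type of $G$. Define
$$\Delta_AF=\sum_{A'\subset A}(-1)^{|A\setminus A'|}F(\xi\cup A').$$
If $A$ and $G$ have no clause in common, then
$$\mathbb E[\chi_G\,\Delta_AF]=(1-p)^{|A|}\,\hat F(A\cup G)\,\mathbb E\chi_G^2.\tag{17}$$
Parseval's identity, (16) and the $L^2$ bound of Lemma 2.1 give
$$\sum_{\text{types }G}|G|\,\hat F(G)^2\|X_G\|_2^2=\sum_{c\in\mathcal C}p\,\mathbb E(\Delta_cF)^2\le Kn.\tag{18}$$

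Put $\omega(G)=v(G)-(k-1)|G|$. A component with $j$ independent cycles contributes $1-j$ to $\omega(G)$. Counting copies gives
$$\|X_G\|_2^2\sim\mu_G\,\alpha^{|G|}n^{\omega(G)}.\tag{19}$$

**Lemma 6.1.**

(a) If $G$ is sparse, the sum of $\chi_{G'}$ over any set of copies of $G$ has $L^8$ norm at most $C\|X_G\|_2$, where $C=C(G,\alpha)$.

(b) For trees $T$, the variables $X_T/\sqrt n$ converge jointly to independent centred Gaussians with variances $\mu_T\alpha^{|T|}$.

*Proof.* Let $E=G_1\cup\dots\cup G_j$. The moment $\mathbb E\prod_i\chi_{G_i}$ vanishes unless every clause of $E$ is covered at least twice. In that case its absolute value is at most $p^{|E|}$. So the tuples with a given union type contribute $O(n^{\omega(E)})$.

Now $\omega(E)$ is at most the number of tree components of $E$. Each of these contains at least two tree components of the $G_i$. For sparse $G_i$ we thus have $\omega(E)\le\frac12\sum_i\omega(G_i)$, which proves (a).

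If the $G_i$ are trees, equality forces them to form identical pairs on disjoint variables. This gives Wick's formula for the limiting moments, and (b) follows. $\square$

For sparse $G$, possibly empty, and a fixed finite set $V_0$ of variables, define
$$Z_G=\|X_G\|_2^{-1}\sum_{G'\cong G,\ G'\text{ avoids }V_0}\chi_{G'} .$$
Then $\|Z_G\|_8\le C$ independently of $V_0$, and $Z_G-X_G/\|X_G\|_2\to0$ in $L^2$. If $A$ uses only variables in $V_0$, then (17) gives
$$\mathbb E[Z_G\,\Delta_AF]=(1+o(1))\,\hat F(A\sqcup G)\,\|X_G\|_2,\tag{20}$$
where $\sqcup$ denotes a union on disjoint variables. We always take $V_0$ large enough to contain the fixed formulas under discussion.

**Lemma 6.2.** For every tree $T$, the coefficient $\hat F(T)$ converges to a limit $\lambda_T$ that does not depend on $\alpha$. For the one-clause tree $T_1$, this limit is $-1$. For every nonempty sparse $G$,
$$\hat F(T\sqcup G)\,\|X_G\|_2\to0.$$

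*Proof.* Fix a sparse $G$, possibly empty. For a nonempty forest $A$, put $\lambda_n(A)=\hat F(A\sqcup G)\|X_G\|_2$. By (18) and (19), $\lambda_n(A)=O(n^{(1-\omega(A))/2})$. So $\lambda_n(A)$ is bounded if $A$ is a tree, and tends to zero if $A$ is disconnected.

Since $F(\xi\cup A)-F=\sum_{\emptyset\ne A'\subset A}\Delta_{A'}F$, equation (20) gives
$$\mathbb E\big[Z_G\,(F(\xi\cup A)-F)\big]=\Sigma_n(A)+o(1),\qquad\Sigma_n(A):=\sum_{\text{trees }A'\subset A}\lambda_n(A').\tag{21}$$
The function $\Sigma_n$ is additive over components.

Consider first $T_1$. By (3), the average of $\Delta_cF$ over $c\in\mathcal C$ is $-\mathbf 1_{H>t}$. By symmetry, $\mathbb E[X_G\Delta_cF]=-\mathbb E[X_G\mathbf 1_{H>t}]$ for every $c$. Since $\mathbb P(H>t)\to1$ and $\|\Delta_cF\|_2\le K$, it follows from (20) that
$$\lambda_n(T_1)\to-\mathbf 1_{G=\emptyset}.$$

Now let $|T|\ge2$, and take $P$ and $Q_b$ from Proposition 5.2. By additivity,
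$$\Sigma_n(P)-\Sigma_n(Q_b)=a\big(\Sigma_n(T)-\Sigma_n(T^-)\big)-b\,\lambda_n(T_1).$$
Apply (21), (16) and Hölder's inequality with exponents $8$ and $8/7$. We get
$$\limsup_n\Big|\Sigma_n(T)-\Sigma_n(T^-)+\frac ba\,\mathbf 1_{G=\emptyset}\Big|\le C\sqrt\eta .$$
Here $C$ does not depend on $\eta$, and $b/a$ depends on neither $n$ nor $\alpha$.

Since $\eta$ is arbitrary, $\Sigma_n(T)-\Sigma_n(T^-)$ converges. Its limit does not depend on $\alpha$, and is zero if $G\ne\emptyset$. This difference equals $\lambda_n(T)$ plus a sum of terms $\lambda_n(A')$ over smaller trees. Induction on $|T|$ completes the proof. $\square$

**Lemma 6.3.** If $G$ is nonempty and is not a tree, then $\hat F(G)^2\|X_G\|_2^2=o(n)$.

*Proof.* Write $G=G_1\sqcup G_2$, where $G_1$ is sparse and every component of $G_2$ has $\omega\le-1$.

*Case 1: $G_2$ is empty and $G_1$ has a tree component.* The claim follows from Lemma 6.2 and (19).

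*Case 2: $G_1$ is nonempty and Case 1 does not apply.* Write $G_1=A\sqcup G'$ with $A$ a single component. Then $\omega(A)+\omega(G_2)\le0$.

The quantity $\Delta_{A\sqcup G_2}F$ is a signed sum of differences $F(\xi\cup E\cup A')-F(\xi\cup E)$, with $E\subset G_2$ and $A'\subset A$. It is therefore bounded in $L^{4/3}$, by (16) and Corollary 2.2. Testing against $Z_{G'}$ in (20) gives $|\hat F(G)|\,\|X_{G'}\|_2\le C$. By (19), $\hat F(G)^2\|X_G\|_2^2=O(1)$.

*Case 3: $G_1$ is empty.* If $\omega(G)\le-2$, the bound $|\hat F(G)|\le Cn$, which follows from (17) and (1), suffices.

Otherwise $G$ is connected and $\omega(G)=-1$. Any $j\ge1$ of its clauses span at least $(k-1)j-1\ge j$ variables, so $G$ is satisfiable by Hall's theorem. Fix its variables to a satisfying assignment, one at a time.

At any stage let $S$ be the current subcube, and let $\phi_s$ count the variables that are constant on the survivors of $S$ at time $s$. By symmetry among the unfixed variables, fixing the next variable has expected cost at most $\mathbb E\int_0^{H(S)}(\phi_s/n)\,ds$.

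The killing rate $2^{-k}(\phi_s)_k/(n)_k$ has expected integral one up to time $H(S)$. Hence $\mathbb E\int_0^{H(S)}(\phi_s/n)^kds\le K$. By Hölder's inequality, the expected cost is at most $Kn^{1-1/k}$.

Thus $\mathbb E[H-H(G)]\le Cn^{1-1/k}$. By monotonicity, (16) and (17), $|\hat F(G)|\le Cn^{1-1/k}$. Since $\|X_G\|_2^2=O(1/n)$, the claim follows. $\square$

By (18), the types with more than $J$ clauses carry variance at most $Kn/J$. There are only finitely many other types. Lemmas 6.2 and 6.3 therefore give
$$\limsup_n\frac1n\,\mathbb E\Big(F-\mathbb EF-\sum_{|T|\le J}\lambda_TX_T\Big)^2\le\frac KJ.\tag{22}$$

## 7. Proofs of the main results

### Proof of Theorems 1 and 2

We pass from $F$ to $H$, and then from $H$ to $M_n$.

*Times before $t$.* By (22) and Lemma 6.1(a), the sequence $(F-\mathbb EF)^2/n$ is uniformly integrable. The event $\{H\le t\}$ has probability $o(1)$, and $F=0$ on it. Therefore $\mathbb P(H\le t)(\mathbb EF)^2/n\to0$. Since $\mathbb EF\sim(\alpha_k-\alpha)n$, we get $\mathbb P(H\le t)=o(1/n)$, and so
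$$\mathbb E(t-H)_+^2=o(n).\tag{23}$$

*Times after $t$.* The Poincaré inequality for a Poisson process [LP] bounds the variance of a functional by the integrated mean square effect of inserting one point. Inserting a clause $c$ at time $s$ lowers $H$ by at most $\min\{H-H(c),(H-s)_+\}$. Applying the inequality conditionally on $\mathcal F_t$, and using Lemma 2.1,
$$\mathbb E\big((H-t)_+-F\big)^2\le\int_t^\infty\min\{K,\ \mathbb E(H-s)_+^2\}\,ds\le K(\alpha_k-\alpha)n+o(n).\tag{24}$$
The last step uses (1) and the exponential bound in Proposition 3.1.

*Discrete time.* Let $\Pi_s$ be the number of arrivals by time $s$. Then $M_n=\Pi_H=H+(\Pi_H-H)$. Optional stopping for the martingale $\Pi_s-s$ gives $\mathbb EM_n=\mathbb EH$ and
$$\mathbb E\big((\Pi_H-H)-(\Pi_t-t)\big)^2=\mathbb E|H-t|=(\alpha_k-\alpha)n+o(n).\tag{25}$$
Also, $\Pi_t-t-X_{T_1}$ is the centred number of repeated clauses, which has variance $O(n^{2-k})$.

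Combine (22)–(25). Since $\lambda_{T_1}=-1$, the one-clause term in (22) cancels against $\Pi_t-t$. This proves the inequality of Theorem 2.

By Lemma 6.1(b) and (19), the sum $n^{-1/2}\sum_{2\le|T|\le J}\lambda_TX_T$ converges in distribution, with convergence of second moments, to a centred Gaussian of variance
$$\sum_{2\le|T|\le J}\lambda_T^2\mu_T\alpha^{|T|}.$$
By (18), this variance is at most $K$. As $J\uparrow\infty$ and $\alpha\uparrow\alpha_k$, it increases to the finite limit $\sigma_k^2=\sum_{|T|\ge2}\lambda_T^2\mu_T\alpha_k^{|T|}$. In the same limit, the $L^2$ error in Theorem 2 tends to zero. This proves both the central limit theorem and $\operatorname{Var}(M_n)/n\to\sigma_k^2$.

If $\sigma_k$ were zero, the probability of satisfiability would fall from $2/3$ to $1/3$ within $o(\sqrt n)$ clauses. This contradicts Wilson's theorem [W], so $\sigma_k>0$. The uniformity in $m$ follows from the continuity of $\Phi$. $\square$

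### Proof of Corollary 3

If $m\le(\alpha+\alpha_k)n/2$, answer "satisfiable". This is correct whp.

Otherwise draw a $\operatorname{Poisson}(\alpha n)$ number, which is whp less than $m$, and let $\xi$ be the corresponding initial set of clauses. Compute $Y=\sum_{2\le|T|\le J}\lambda_TX_T$ in time $n^{O(kJ)}$. Answer "satisfiable" exactly when $m<\lfloor\mathbb EM_n\rfloor+Y$.

An error requires $|M_n-m|\le|M_n-\lfloor\mathbb EM_n\rfloor-Y|$. For any $\varepsilon>0$, either the left side is at most $\varepsilon\sqrt n$ or the right side exceeds $\varepsilon\sqrt n$. By Theorems 1 and 2, the error probability is at most
$$\frac{\varepsilon}{\sigma_k}+\frac{K(\alpha_k-\alpha+1/J)}{\varepsilon^2}+o(1),$$
uniformly in $m$. Choose $\varepsilon$ first, and then $\alpha$ and $J$. The finitely many real constants used by the algorithm can be replaced by sufficiently close rationals. $\square$
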